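\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cB}{\mathsf{B}}
\newcommand{\cD}{\mathsf{D}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\cT}{\mathsf{T}}
\newcommand{\cV}{\mathsf{V}}
\newcommand{\cZ}{\mathsf{Z}}
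\newcommand{\Calk}{\mathsf{Calk}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\topo}{\mathrm{top}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}

\title{Counterexamples to the noncommutative Hodge and Weil conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth and proper $\ZZ$-graded dg categories by gluing pairs of pants with coefficients in the derived category of an abelian variety. Over~$\CC$, they disprove the noncommutative Hodge conjecture, the purity of the Hodge structure on topological K-theory, and the noncommutative forms of the standard conjecture~$D$ and of Voevodsky's nilpotence conjecture. Over every finite field, they disprove the noncommutative Weil conjecture.
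\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
The purpose of this paper is to show that several of the main conjectures on algebraic cycles become false when smooth projective varieties are replaced by smooth and proper dg categories.

Such categories are the noncommutative counterparts of smooth projective varieties, and they share some deep properties with them. For instance, in characteristic~$0$ their Hodge-to-de Rham spectral sequence degenerates, by a theorem of Kaledin~\cite{Kaledin}. Following Kontsevich, see \cite{Kontsevich,KKP}, it has been expected that their cohomology behaves like that of a pure motive. Precise conjectures to this effect have been made both over~$\CC$ and over finite fields.

\subsection{}
Our first result concerns Hodge theory. For a smooth and proper dg category~$\cB$ over~$\CC$, Blanc~\cite{Blanc} factors the Chern character through topological K-theory:
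\[
K_0(\cB)\longrightarrow K_0^{\topo}(\cB)\xrightarrow{\ \ch\ }\HP_0(\cB).
\]
The Hodge filtration $F^p\HP_0(\cB)$ is the image of $\HC^-_{2p}(\cB)$ in $\HP_{2p}(\cB)\cong\HP_0(\cB)$. The \emph{purity conjecture} of Katzarkov, Kontsevich and Pantev~\cite{KKP}, with Blanc's rational structure, says that these data form a pure Hodge structure of weight~$0$. The \emph{noncommutative Hodge conjecture} says that a rational topological class whose Chern character lies in~$F^0$ comes from $K_0(\cB)_\QQ$. It was formulated by Perry~\cite{Perry} for admissible subcategories of derived categories of varieties, and by Lin~\cite{Lin} for dg categories in general.

\begin{theorem*}
There exist a smooth and proper dg category $\cB$ over~$\CC$ and a $2$-dimensional subspace $\Lambda\subset K_0^{\topo}(\cB)_\QQ$ such that $\ch$ embeds $\Lambda\otimes\CC$ into $F^0\HP_0(\cB)$, and
\begin{enumerate}
\item no non-zero element of $\Lambda$ has the Chern character of a class in $K_0(\cB)_\QQ$;
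\item $\ch(\Lambda\otimes\CC)\cap F^1\neq0$.
\end{enumerate}
In particular, the noncommutative Hodge conjecture and the purity conjecture are false.
\end{theorem*}

\subsection{}
Our second result concerns three further conjectures. The \emph{noncommutative standard conjecture~$D$} of Marcolli and Tabuada~\cite{MT} says that a class in the kernel of the Euler form has Chern character zero in~$\HP_0$. The \emph{noncommutative nilpotence conjecture}, see~\cite{BMT}, says that some external power of such a class vanishes. Over~$\FF_q$, the \emph{noncommutative Weil conjecture}, proposed by Kontsevich~\cite{Kontsevich} and made precise by Tabuada~\cite{Tabuada}, concerns the Frobenius on topological periodic cyclic homology $\TP_*(\cB)[1/p]$. It says that the eigenvalues have absolute value~$1$ on the even part and $\sqrt q$ on the odd part.

\begin{theorem*}\leavevmode
\begin{enumerate}
\item There exist a smooth and proper dg category $\cB$ over~$\CC$ and a numerically trivial class in $K_0(\cB)_\QQ$ whose Chern character in $\HP_0(\cB)$ is non-zero. The noncommutative standard conjecture~$D$ and the noncommutative nilpotence conjecture are false.
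\item Over every finite field~$\FF_q$, there is a smooth and proper dg category $\cB$ such that an integral power of~$q$ is an eigenvalue of Frobenius on $\TP_1(\cB)[1/p]$. The noncommutative Weil conjecture is false.
\end{enumerate}
\end{theorem*}

Our categories are not admissible subcategories of derived categories of smooth projective varieties, so the classical conjectures are not affected. Nor do we disprove Blanc's conjecture that $\ch\otimes\CC$ is an isomorphism.

\subsection{}
All the examples come from one family of categories~$\cD_t$, with $t\in k^*$; see Theorem~\ref{thm:main}. The model is the Fukaya category of a closed surface of genus at least~$2$, which can be glued from categories attached to pairs of pants. That category is only $\ZZ/2$-graded, because the Euler characteristic of the surface is non-zero. We cancel this obstruction by taking coefficients in the derived category of an abelian variety, where relations between Fourier--Mukai transforms produce a non-trivial shift. The point class and the fundamental class of the surface then give two odd cohomology classes of different weights, and $t$ governs the extension between them.

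\subsection{}
The untwisted category of a pair of pants is well known; see \cite{AAEKO,DK}. The idea of gluing such categories along localisations is due to Lee~\cite{Lee}, and was carried out for closed surfaces, in the $2$-periodic setting, by Pascaleff and Sibilla~\cite{PS}; see also~\cite{AEK}. Fukaya categories with coefficients were proposed by Kapranov and Schechtman~\cite{KS}. The relations that we use are Mukai's~\cite{Mukai}, and the central extension behind them was studied by Polishchuk~\cite{Polishchuk}. Working modulo finite-dimensional spaces goes back to Tate~\cite{Tate}.

The closest earlier negative results that we know are those of Efimov~\cite{Efimov}, on categories that are only smooth or only proper. On the positive side, purity holds for admissible subcategories of derived categories of varieties, see~\cite{Perry}, and the Hodge conjecture holds for smooth and proper connective dg algebras, see~\cite{Lin}.

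\subsection{Notation.}
We work over a field~$k$ and view dg categories as $k$-linear stable $\infty$-categories. Small categories are idempotent complete and are denoted by sans serif letters. Script letters denote presentable categories, and $\Fun$ denotes the category of $k$-linear continuous (colimit-preserving) functors. We write $\Hom$ for the mapping complex and $\Hom^*$ for its cohomology. \emph{From now on, K-theory is non-connective and has rational coefficients.} The class of a unit~$t$ in~$K_1$ is written~$\{t\}$.

\section{Generalities on dg categories}

We recall the localisation theorem; see \cite[Theorem~2.1]{Neeman}.

\begin{theorem}[Thomason--Neeman]\label{thm:TN}
Let $\sP$ be compactly generated, with compact objects~$\cP$. Let $\cS\subset\cP$ be a thick subcategory, and let $\sZ\subset\sP$ be its right orthogonal. The inclusion of~$\sZ$ has a left adjoint~$L$, whose kernel is generated by~$\cS$. The category $\sZ$ is compactly generated, and $L$ identifies its category $\cZ$ of compact objects with the idempotent completion of $\cP/\cS$. In particular, $Z\oplus Z[1]$ lifts to~$\cP$ for every $Z\in\cZ$.
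\end{theorem}

We then call $\cS\to\cP\to\cZ$ an \emph{exact sequence}. It induces long exact sequences in K-theory and in periodic cyclic homology, compatible with the Chern character; see~\cite{BGT}.

\subsection{}\label{subsec:perfect}
A continuous functor is called \emph{perfect} if it is a compact object of the functor category. A compactly generated category is smooth if and only if its identity functor is perfect. It then has a single compact generator, so that it is the derived category of a dg algebra.

Let $\Psi$ be perfect, let $u$ have a continuous right adjoint~$u^R$, and let $v$ be continuous with a left adjoint~$v^L$. Then $u\Psi v$ is perfect, because
\[
\Hom(u\Psi v,\Psi')=\Hom(\Psi,u^R\Psi'v^L).
\]

\subsection{}\label{subsec:Calk}
Let $\cV$ be the category of complexes of vector spaces whose cohomology has countable dimension, and let $\Calk$ be the idempotent completion of $\cV/\Perf(k)$. As $\cV$ has countable sums, $K(\cV)=0$. The boundary map $K_1(\Calk)\to K_0(k)=\QQ$ is the index. Up to sign, it sends the class of an endomorphism with finite-dimensional cone to the Euler characteristic of that cone.

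\subsection{}\label{subsec:skew}
In the rest of the paper, $\cT$ is a non-zero smooth and proper category, and $\sT$ is its ind-completion. For an autoequivalence~$g$ of~$\cT$, let $\sT[g]$ be the category of pairs $(M,\,x\colon gM\to M)$ with $M\in\sT$. We call these pairs modules. Their mapping complexes are
\begin{equation}\label{eq:homx}
\Hom_x(M,M')=\fib\big(\Hom(M,M')\to\Hom(gM,M')\big),
\end{equation}
where the map is $f\mapsto x\circ gf-f\circ x$. The free module on $F\in\sT$ is $F[x]=\bigoplus_{n\geq0}g^nF$.

Let $\sZ(g)\subset\sT[g]$ be the full subcategory on which $x$ is invertible, and let $\cZ(g)$ be its category of compact objects. The inclusion of $\sZ(g)$ has the left adjoint $M\mapsto M[x^{-1}]=\varinjlim g^{-n}M$. The category $\cZ(g)$ is generated by the image of the functor
\[
C\colon\cT\to\cZ(g),\qquad CF=F[x^{\pm1}]=\bigoplus_{n\in\ZZ}g^nF.
\]
Multiplication by $x$ is an isomorphism $Cg\cong C$, and
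\begin{equation}\label{eq:Laurent}
\Hom(CF,CF')=\bigoplus_{n\in\ZZ}\Hom(F,g^nF').
\end{equation}

An isomorphism $g'\cong hg^{-1}h^{-1}$ gives an equivalence $\theta\colon\sZ(g)\to\sZ(g')$, which sends $M$ to $hM$ and inverts the structure map. We have $\theta C=Ch$, and $\theta$ carries the summand of index~$n$ in~\eqref{eq:Laurent} to the summand of index~$-n$.

\section{The category of a pair of pants}

Throughout this section, $\sigma$ and $\tau$ are autoequivalences of~$\cT$, and $\rho=(\tau\sigma)^{-1}[-2]$.

\subsection{}
Let $\sP=\sP(\sigma,\tau)$ be the fibre product $\sT[\sigma]\times_{\sT}\sT[\tau]$, formed with the functors that take the cofibre of the structure map. An object~$X$ consists of modules $(M,x)$ and $(N,y)$ with a common cofibre $V=\cof(x)=\cof(y)$, and
\begin{equation}\label{eq:homP}
\Hom(X_1,X_2)=\Hom_x(M_1,M_2)\times_{\Hom(V_1,V_2)}\Hom_y(N_1,N_2).
\end{equation}
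Put $W=M\times_VN$. To give $X$ is the same as to give two fibre sequences
\begin{equation}\label{eq:triangles}
\sigma M\to W\to N,\qquad \tau N\to W\to M
\end{equation}
with the same middle term. The maps $x$ and $y$ are the composites through~$W$. We regard $M$, $N$, $V$ and $W$ as functors $\sP\to\sT$; they preserve limits and colimits.

Rotating the sequences~\eqref{eq:triangles}, and applying $\tau$ to the first, we obtain
\[
\tau W\to\tau N\to\tau\sigma M[1],\qquad M[-1]\to\tau N\to W.
\]
This defines an equivalence $\sP(\sigma,\tau)\simeq\sP(\tau,\rho)$, which we call \emph{rotation}. The components of the rotated object are
\[
M'=W,\qquad N'=\tau\sigma M[1],\qquad W'=\tau N,
\]
and we denote its structure maps by $x'$ and~$y'$.

By~\eqref{eq:homP}, the left adjoint of~$W$ is given by $RF=(F[x],F[y])$. Let $R'$ be the left adjoint of~$W'$, which has the same description after rotation. As $W$ and $W'$ are jointly conservative, the objects $RF$ and $R'F$, for $F\in\cT$, are compact generators. We write $\cP$ for the category of compact objects of~$\sP$.

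\begin{lemma}\label{lem:Psmooth}
The category $\sP$ is smooth.
\end{lemma}

\begin{proof}
The category $\Fun(\sP,\sP)$ is obtained from $\Fun(\sP,\sT)$ by the construction that gives $\sP$ from~$\sT$. The components of the identity are the functors $M$, $N$ and~$V$, which are perfect by Section~\ref{subsec:perfect} and the smoothness of~$\sT$. Since \eqref{eq:homx} and~\eqref{eq:homP} are finite limits, the identity is compact.
\end{proof}

\subsection{}\label{subsec:ends}
The three \emph{ends} of~$\sP$ are the full subcategories
\[
\sZ_1=\{N=0\},\qquad\sZ_2=\{M=0\},\qquad\sZ_3=\{W=0\}.
\]
We identify them with $\sZ(\sigma)$, $\sZ(\tau)$ and $\sZ(\rho)$ by means of the module-valued functors
\[
\pi_1=(M,x),\qquad\pi_2=(N,y)[1],\qquad\pi_3=(N',y').
\]
(The shift in~$\pi_2$ will make the signs uniform.) Rotation permutes the ends cyclically. On~$\sZ_2$, the map $W\to N$ identifies $(M',x')$ with $(N,y)$.

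The following facts are immediate from~\eqref{eq:homP} for the first two ends, and follow in general by rotation.
\begin{itemize}
\item The three ends are mutually orthogonal.
\item The inclusion $\iota_i\colon\sZ_i\to\sP$ has a left adjoint~$L_i$, which applies $\pi_i$ and then inverts the structure map.
\item The left adjoint of~$\pi_i$ restricts to $\iota_i$ on modules with invertible structure map.
\end{itemize}
Hence $\sZ=\sZ_1\times\sZ_2\times\sZ_3$ embeds in~$\sP$ by a continuous functor~$\iota$, with left adjoint $L=(L_1,L_2,L_3)$. Writing $C_i$ for the functor~$C$ at the $i$-th end, we have
\begin{equation}\label{eq:LR}
LRF=(C_1F,\,C_2F[1],\,0),\qquad LR'F=(0,\,C_2F[1],\,C_3F).
\end{equation}

We call an object of~$\sP$ \emph{finite} if its components $M$ and $N$ lie in~$\cT$. Then so do $V$ and~$W$, and finiteness is preserved by rotation.

\begin{proposition}\label{prop:kernel}
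Assume that $\sigma^n\tau^n\cong\tau^n\sigma^n$ for some $n\geq1$. Then $\sZ$ is the right orthogonal of a thick subcategory $\cS\subset\cP$ that consists of finite objects. In particular, there is an exact sequence $\cS\to\cP\to\cZ$.
\end{proposition}

\begin{proof}
The composites $\sigma W\to\sigma M\to W$ and $\tau W\to\tau N\to W$ correspond to natural maps $x\colon R\sigma\to R$ and $y\colon R\tau\to R$. By~\eqref{eq:triangles}, their composite in either order is zero. The map $x$ becomes invertible under~$L_1$, and $y$ becomes invertible under~$L_2$. For $F\in\cT$, the square
\[
\begin{array}{ccc}
R\sigma^n\tau^nF&\xrightarrow{\ x^n\ }&R\tau^nF\\[2pt]
{\scriptstyle y^n}\big\downarrow&&\big\downarrow{\scriptstyle y^n}\\[2pt]
R\sigma^nF&\xrightarrow{\ x^n\ }&RF
\end{array}
\]
commutes up to homotopy, because both composites vanish. (The left arrow uses the hypothesis.) Let $Q(F)$ be the cone of the bottom arrow. Extend the square to a morphism of triangles, and let $S(F)$ be the cone of the resulting map $Q(\tau^nF)\to Q(F)$. Let $\cS$ be the thick subcategory generated by the~$S(F)$. By construction, $L_1$ and $L_2$ kill~$S(F)$, and so does~$L_3$ because $L_3R=0$.

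We show that $S(F)$ is finite. Its component $M$ is a compact module with $M[x^{-1}]=0$. So some power $x^j$ is zero as a map of modules, and $M$ is a summand of $\cof(x^j)$. As an object of~$\sT$, this cofibre is an iterated extension of the objects $\sigma^iV$ with $0\leq i<j$, which lie in~$\cT$. Thus $M\in\cT$, and likewise $N\in\cT$.

It remains to show that an object $X$ that is right orthogonal to~$\cS$ lies in~$\sZ$. We may replace $X$ by the fibre of $X\to L_1X\oplus L_2X$, and so assume that $M[x^{-1}]=N[y^{-1}]=0$. Then, for all $F\in\cT$,
\[
\varinjlim_j\Hom^*(R\sigma^{nj}F,X)=0,\qquad\varinjlim_j\Hom^*(R\tau^{nj}F,X)=0.
\]
Applying the second equality to $F$ and to $\sigma^nF$, we get $\varinjlim_j\Hom^*(Q(\tau^{nj}F),X)=0$. The transition maps in this system are bijective by the assumption on~$X$. Hence $\Hom^*(Q(F),X)=0$ for all~$F$. So the transition maps in the first system are bijective too, and $\Hom^*(RF,X)=0$ for all~$F$. This means that $W=0$; that is, $X\in\sZ_3$.
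\end{proof}

Let $H\colon\cZ^{\op}\otimes\cZ\to\Calk$ be the functor induced by $\Hom$.

\begin{proposition}\label{prop:half}
Under the same assumption, the functor $\Hom\colon\cP^{\op}\otimes\cP\to\cV$ descends to a functor $H_\cP\colon\cZ^{\op}\otimes\cZ\to\Calk$, and $L$ induces a natural transformation $H_\cP\to H$. For $F,F'\in\cT$:
\begin{enumerate}
\item $H_\cP(C_iF,C_jF')=0$ if $i\neq j$;
\item $H_\cP(C_iF,C_iF')$ maps isomorphically onto the direct summand of~\eqref{eq:Laurent} given by $n\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first assertion it suffices to show that $\Hom(X,S)$ and $\Hom(S,X)$ are finite-dimensional when $S$ is finite and $X$ is $RF$ or~$R'F$. By rotation we may take $X=RF$. The complex $\Hom(RF,S)=\Hom(F,W(S))$ is finite-dimensional as $\cT$ is proper.

For $\Hom(S,RF)$ we use~\eqref{eq:homP}. Let $M\in\cT$ be the first component of~$S$. In the map
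\[
\bigoplus_{n\geq0}\Hom(M,\sigma^nF)\longrightarrow\bigoplus_{n\geq0}\Hom(\sigma M,\sigma^nF)
\]
of~\eqref{eq:homx}, filter the source by $n<j$ and the target by $n\leq j$. We get an isomorphism on all graded pieces with $j\geq1$. Hence $\Hom_x(M,F[x])\cong\Hom(\sigma M,F)[-1]$ is finite-dimensional. The same holds for~$N$, and the third term of~\eqref{eq:homP} is finite-dimensional as well.

The unit $RF'\to\iota LRF'$ is the inclusion $F'[x]\subset F'[x^{\pm1}]$ on the component~$M$, and $F'[y]\subset F'[y^{\pm1}]$ on the component~$N$. On~$W$ it differs from the sum of these two inclusions by the object $F'\in\cT$. Hence, for $X=RF$ or $R'F$, the map
\[
\Hom(X,RF')\longrightarrow\Hom(LX,LRF')
\]
is, in $\Calk$, the split inclusion of the non-negative parts at the ends involved. By rotation the same is true for $R'F'$. Now decompose both sides according to~\eqref{eq:LR}. Every pair $(i,j)$ occurs in one of the four cases, and $H(C_iF,C_jF')=0$ for $i\neq j$. This gives (i) and~(ii).
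\end{proof}

\section{Gluing along a graph}\label{sec:gluing}

\begin{definition}
A triple $(\sigma,\tau,\rho)$ of autoequivalences of~$\cT$ is \emph{admissible of degree}~$d$ if $\rho\tau\sigma\cong[-2d]$ and $\sigma^n\tau^n\cong\tau^n\sigma^n$ for some $n\geq1$.

A \emph{marked graph} is a finite connected trivalent graph in which every edge joins a white vertex to a black vertex, together with the following data.
\begin{itemize}
\item At each vertex, the three half-edges are ordered and are labelled by an admissible triple.
\item Each edge, with label $g$ on the white side and $g'$ on the black side, has a \emph{conjugator}: an autoequivalence~$h$ with an isomorphism $g'\cong hg^{-1}h^{-1}$.
\end{itemize}
Multiple edges are allowed. The \emph{degree} of a marked graph is the sum of the degrees of its triples. It is \emph{balanced} if every triple has degree~$1$.
\end{definition}

\subsection{}
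Fix a balanced marked graph. Let $\sP_+$ (resp.\ $\sP_-$) be the product of the categories $\sP(\sigma,\tau)$ over the white (resp.\ black) vertices. The ends of either product are indexed by the edges. The equivalences~$\theta$ of Section~\ref{subsec:skew} identify the two products of ends with one category $\sZ=\prod_e\sZ_e$. We obtain localisations $L_\pm\colon\sP_\pm\to\sZ$ with right adjoints~$\iota_\pm$, and exact sequences $\cS_\pm\to\cP_\pm\to\cZ$. Define
\[
\cD=\cP_+\times_{\cZ}\cP_-.
\]

\begin{theorem}\label{thm:glue}
The category $\cD$ is smooth and proper, and $\cS_+\to\cD\to\cP_-$ is an exact sequence. In particular, there is a Mayer--Vietoris sequence
\begin{equation}\label{eq:MV}
K_i(\cD)\to K_i(\cP_+)\oplus K_i(\cP_-)\xrightarrow{\,L_+-L_-\,}K_i(\cZ)\xrightarrow{\ \delta\ }K_{i-1}(\cD),
\end{equation}
and similarly for~$\HP$.
\end{theorem}

\begin{proof}
Let $\sD=\sP_+\times_\sZ\sP_-$, with projections $p_+$, $p_-$, $p_0$ to $\sP_+$, $\sP_-$, $\sZ$. These have the continuous and fully faithful right adjoints
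\[
r_+X=(X,\iota_-L_+X),\qquad r_-X=(\iota_+L_-X,X),\qquad r_0Z=(\iota_+Z,\iota_-Z).
\]
The objects of~$\cD$ are compact in~$\sD$, and we claim that they generate it. Let $X$ be right orthogonal to~$\cD$. Testing against $(S,0)$ with $S\in\cS_+$ shows that $X=r_-p_-X$. For $X'\in\cP_-$, the object $X'\oplus X'[1]$ extends to~$\cD$ by Theorem~\ref{thm:TN}. Hence $p_-X=0$, which proves the claim. The kernel of~$p_-$ is generated by~$\cS_+$, so we obtain the stated exact sequence. Comparing it with $\cS_+\to\cP_+\to\cZ$ gives~\eqref{eq:MV}.

\emph{Properness.} The map $H_{\cP_+}\oplus H_{\cP_-}\to H$ is an isomorphism on generators of~$\cZ$. Indeed, by Proposition~\ref{prop:half} and Section~\ref{subsec:skew}, the two summands are the parts $n\geq0$ and $n\leq0$ of~\eqref{eq:Laurent}, and their overlap is finite-dimensional. So the map is an isomorphism on all objects. It follows that the mapping complexes of~$\cD$ vanish in $\Calk$; that is, they are finite-dimensional.

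\emph{Smoothness.} We first show that $p_jr_i$ is perfect for all $i,j\in\{+,-,0\}$. If $\{i,j\}\neq\{+,-\}$, this functor is $\id_{\sP_\pm}$, $L_\pm$, $\iota_\pm$ or $L_+\iota_+$, and Lemma~\ref{lem:Psmooth} and Section~\ref{subsec:perfect} apply.

The functor $p_-r_+=\iota_-L_+$ is a sum over the edges. Consider one edge, with labels $g$, $g'$ and conjugator~$h$. Let $\pi\colon\sP_+\to\sT[g]$ and $\pi'\colon\sP_-\to\sT[g']$ be the corresponding functors of Section~\ref{subsec:ends}, and let $\pi'_!$ be the left adjoint of~$\pi'$. The summand for this edge sends $X$ to $\pi'_!\theta(M[x^{-1}])$, where $(M,x)=\pi X$. The mapping telescope expresses $\theta(M[x^{-1}])\in\sT[g']$, functorially in~$X$, as the cofibre of an endomorphism of
\[
\bigoplus_{n\geq0}hg^{-n}M,
\]
which is the free module on~$hM$. The summand is therefore the cofibre of an endomorphism of $u\circ h\circ v$. Here $v\colon\sP_+\to\sT$ sends $X$ to~$M$ and has a left adjoint, while $u\colon\sT\to\sP_-$ has a continuous right adjoint. By Section~\ref{subsec:perfect}, the summand is perfect. The case of $p_+r_-$ is symmetric.

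Now $\id_\sD=r_+p_+\times_{r_0p_0}r_-p_-$. So any $\Psi\in\Fun(\sD,\sD)$ is naturally a finite limit of the functors $r_jp_j\Psi r_ip_i$, and $\Hom(\id,\Psi)$ is a finite limit of the complexes
\[
\Hom(\id,r_jp_j\Psi r_ip_i)=\Hom(p_jr_i,\,p_j\Psi r_i).
\]
These commute with colimits in~$\Psi$. Hence $\id_\sD$ is perfect.
\end{proof}

\section{Balanced graphs from abelian varieties}\label{sec:graph}

For $\cT=\Perf(k)$ every marked graph has degree~$0$, so none is balanced. In this section we find a balanced graph for a power of an elliptic curve~$E$ over~$k$.

\subsection{}
Let $A=E\times E$, and let $\Theta=\Theta_1\otimes\Theta_2$ be its product polarisation, where $\Theta_i$ is the pull-back of $\mathscr{O}_E(0)$ by the projection~$\mathrm{pr}_i$. We use the same letter for a line bundle and for the tensor product with it. The Fourier--Mukai transform~$\Phi$ of the principally polarised surface $(A,\Theta)$ satisfies
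\begin{equation}\label{eq:Mukai}
\Phi^4\cong[-4],\qquad(\Theta\Phi)^6\cong[-4];
\end{equation}
see \cite[Theorem~3.13]{Mukai}. Let $G$ be the group of isomorphism classes of autoequivalences of $\Perf(A)$ generated by $\Phi$, $\Theta_1$, the shift~$[2]$, and $\SL_2(\ZZ)\subset\operatorname{Aut}(A)$.

\begin{lemma}\label{lem:positive}
There is a marked graph of positive degree whose labels and conjugators lie in~$G$.
\end{lemma}

\begin{proof}
Let $U$ be the $\QQ$-vector space generated by symbols $\langle g\rangle$, for $g\in G$, with relations $\langle hgh^{-1}\rangle=\langle g\rangle=-\langle g^{-1}\rangle$. The \emph{boundary} of an admissible triple is $\langle\sigma\rangle+\langle\tau\rangle+\langle\rho\rangle\in U$. We claim that some linear combination of admissible triples has boundary zero and non-zero degree.

If not, there is a linear form $\varphi$ on~$U$ such that $\varphi(\sigma)+\varphi(\tau)+\varphi(\rho)=-d$ for every admissible triple of degree~$d$. Then $\varphi([2])=1$, and $\varphi(\tau\sigma)=\varphi(\tau)+\varphi(\sigma)$ whenever $\sigma^n$ and $\tau^n$ commute for some $n\geq1$. By~\eqref{eq:Mukai}, $\varphi(\Phi)=-1/2$ and $\varphi(\Theta\Phi)=-1/3$. Since $\Phi^4$ is central, it follows that $\varphi(\Theta)=1/6$. On the other hand, the theorem of the cube gives
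\[
(\mathrm{pr}_1+\mathrm{pr}_2)^*\mathscr{O}_E(0)\otimes(\mathrm{pr}_1-\mathrm{pr}_2)^*\mathscr{O}_E(0)\cong\Theta_1^{\otimes2}\otimes\Theta_2^{\otimes2}.
\]
The four line bundles that occur here are conjugate under $\SL_2(\ZZ)$. Hence $2\varphi(\Theta_1)=4\varphi(\Theta_1)$, and $\varphi(\Theta)=0$. This contradiction proves the claim.

Replacing $(\sigma,\tau,\rho)$ by $(\tau^{-1},\sigma^{-1},\rho^{-1})$ changes the sign of both the boundary and the degree. So there is a finite list of admissible triples with total boundary zero and positive total degree. Among its entries, each conjugacy class occurs as often as the inverse class. Take a white and a black copy of the list, and match the white entries bijectively with black entries in the inverse conjugacy class. Some connected component of the resulting graph has positive degree.
\end{proof}

\subsection{}
Let $m$ be a positive even integer, and put $Y=(A^8)^m$. The group
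\[
\Gamma=\big(\{\pm1\}^8\rtimes\mathfrak S_8\big)^m\rtimes\ZZ/m
\]
acts on~$Y$ and is generated by four elements $\gamma_1,\dots,\gamma_4$. Let $\varepsilon\colon\Gamma\to\{\pm1\}$ be the product of the sign characters of the $m$ copies of~$\mathfrak S_8$. Put $h_j=\gamma_j^*$ if $\varepsilon(\gamma_j)=1$, and $h_j=\gamma_j^*[1]$ otherwise. We write $\chi$ for the Euler form.

\begin{lemma}\label{lem:class}
There is a class $a\in K_0(Y)$ with $\chi(a,a)\neq0$ that is fixed by the~$h_j$ and by $g^{\boxtimes8m}$ for all $g\in G$, and such that
\begin{equation}\label{eq:coinv}
K_1(Y)=a\cdot K_1(k)+\sum_{j=1}^4(1-h_j)K_1(Y).
\end{equation}
\end{lemma}

\begin{proof}
The even $\ell$-adic cohomology $H^{\mathrm{ev}}(A)$ has dimension~$8$. So the $\varepsilon$-isotypic part of $H^*(Y)$ is the line $\big(\bigwedge^8H^{\mathrm{ev}}(A)\big)^{\otimes m}$. As $\varepsilon^2=1$, the intersection form and the Mukai pairing are non-degenerate on it.

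The action of $\SL(H^1(E))$ on $H^*(Y)$ commutes with~$\Gamma$, hence is trivial on this line. By classical invariant theory, the invariants of $\SL(H^1(E))$ are polynomials in divisor classes. The line is therefore spanned by an algebraic class, and the $\varepsilon$-part of the rational Chow motive of~$Y$ is the sum of a power of the Lefschetz motive and a motive without cohomology. The latter is zero: summands of motives of abelian varieties are finite-dimensional, and a finite-dimensional motive without cohomology vanishes; see~\cite{Kimura}. Rational K-theory is the sum of the higher Chow groups, see~\cite{Bloch}. It follows that the $\varepsilon$-part of $K_0(Y)$ is a line $\QQ a$ with $\chi(a,a)\neq0$, and that the $\varepsilon$-part of $K_1(Y)$ is $a\cdot K_1(k)$. As $h_j$ acts by $\varepsilon(\gamma_j)\gamma_j^*$, it fixes~$a$, and \eqref{eq:coinv} holds.

Every $g\in G$ commutes with $(-1)^*$. Hence $g^{\boxtimes8m}$ commutes with~$\Gamma$, and it multiplies $a$ by $\det(g\,|\,H^{\mathrm{ev}}(A))^m$. The determinant is rational, by the same argument applied to~$A^8$. It is a root of unity, because $G$ is generated by elements that act on cohomology unipotently or with finite order. Since $m$ is even, $a$ is fixed.
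\end{proof}

\subsection{}\label{subsec:final}
We now construct a balanced graph for $\cT=\Perf(Y)$. Start from the graph of Lemma~\ref{lem:positive}, of degree $d>0$ and with $2\nu$ vertices. Replace each label and conjugator by its $8m$-th external power, where $m$ is so large that $\mu=4md-\nu\geq5$. The degree is now $8md$.

Choose an edge, with white label~$g$ and conjugator~$h$, and replace it by the chain
\[
\circ\;\text{---}\;\bullet\;=\!=\;\circ\;\text{---}\;\bullet
\]
with a double edge in the middle. Both new vertices carry the triple $(g^{-1},g,\id)$, of degree~$0$. One of the two middle edges has label $\id$ on both sides and may be given any conjugator; we call it \emph{free}. The other three edges have white label~$g$, and conjugators $\id$, $\id$ and~$h$ from left to right. We perform this operation $\mu$ times, each time on the rightmost edge. Four of the free edges receive the conjugators $h_1,\dots,h_4$, and the others receive the identity. Let $e_0$ be one of the latter.

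The graph now has $2\nu+2\mu=8md$ vertices, which equals its degree. Shifting the two labels of an edge by $[2]$ and~$[-2]$ moves one unit of degree between its endpoints. The edges that are not free form a connected graph, so we can make every degree equal to~$1$ without changing the free edges. The result is a balanced graph in which all labels and conjugators fix~$a$.

\section{K-theory of the glued categories}

For a proper category~$\cD$, the functor $\Hom$ induces a pairing
\[
\langle\ ,\ \rangle\colon K_1(\cD^{\op})\otimes K_{-1}(\cD)\longrightarrow K_0(k)=\QQ.
\]
The rest of this section is devoted to the proof of the following result.

\begin{theorem}\label{thm:main}
Let $k$ be finite or algebraically closed. There exist smooth and proper dg categories $\cD_t$ over~$k$ and classes $\eta_t\in K_{-1}(\cD_t)$, for $t\in k^*$, with the following properties.
\begin{enumerate}
\item\label{main1} There is a class $\xi\in K_1(\cD_1^{\op})$ with $\langle\xi,\eta_1\rangle=1$.
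\item\label{main2} We have $\{t\}\cdot\eta_t=0$ in $K_0(\cD_t)$.
\item\label{main3} If $k$ has characteristic~$0$, then $\ch(\eta_t)\neq0$ in $\HP_{-1}(\cD_t)$.
\end{enumerate}
\end{theorem}

\subsection{}\label{subsec:lambda}
For an autoequivalence~$g$ of~$\cT$, let $\overline K(g)$ be the cofibre of the map of spectra $C\colon K(\cT)\to K(\cZ(g))$. If $u$ is an autoequivalence of~$\cT$, the map $K(\cT)\to\overline K(g)$ induced by~$Cu$ comes with a null-homotopy. An isomorphism $\psi\colon Cu\to Cu'$ therefore defines a homomorphism
\[
[\psi]\colon K_0(\cT)\longrightarrow\overline K_1(g).
\]
It is additive under composition of isomorphisms, and it vanishes if $\psi$ comes from an isomorphism $u\to u'$. Moreover, $[\psi v](b)=[\psi](vb)$ for any autoequivalence~$v$.

Let $\lambda_g$ be the homomorphism attached to $x\colon Cg\to C$. Two classes in $K_1(\cZ(g))$ that lift $\lambda_g(a)$ differ by an element of $C_*K_1(\cT)$. For $g=\id$, one such lift is $a\cdot\{x\}$. The equivalence~$\theta$ inverts~$x$, so it carries $\lambda_g(a)$ to $-\lambda_{g'}(ha)$.

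\begin{lemma}\label{lem:fund}
Suppose that $\sigma$ and $\tau$ fix $a\in K_0(\cT)$. Then there is a class in $K_1(\cP)$ whose images under $L_1$, $L_2$, $L_3$ lift $\lambda_\sigma(a)$, $\lambda_\tau(a)$, $\lambda_\rho(a)$.
\end{lemma}

\begin{proof}
Let $M_!,N_!\colon\cT\to\cP$ be the left adjoints of $M$ and~$N$. Passing to left adjoints in~\eqref{eq:triangles} gives fibre sequences
\[
M_!\to R\to N_!\tau^{-1},\qquad N_!\to R\to M_!\sigma^{-1}.
\]
Represent $a$ by a point of $\Omega^\infty K(\cT)$. By additivity, the two sequences give paths
\begin{equation}\label{eq:loop}
M_!a+N_!\tau^{-1}a\ \rightsquigarrow\ Ra\ \rightsquigarrow\ M_!\sigma^{-1}a+N_!a
\end{equation}
in $\Omega^\infty K(\cP)$. Choose paths from $\sigma^{-1}a$ and from $\tau^{-1}a$ to~$a$. Their images under $M_!$ and~$N_!$ close \eqref{eq:loop} to a loop, and we claim that its class has the required property. The functors $L_iM_!$ and $L_iN_!$ are zero or of the form~$C_iu$, so the closing paths do not contribute in~$\overline K$.

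At the first end, $L_1N_!=0$ and $L_1M_!=C_1$. The path~\eqref{eq:loop} follows the isomorphism $x\colon C_1\to C_1\sigma^{-1}$, and gives $\lambda_\sigma(a)$.

At the second end, $L_2M_!=0$ and $L_2N_!=C_2[1]$. The path follows $y\colon C_2[1]\to C_2\tau^{-1}[1]$ backwards, and gives $-\lambda_\tau(-a)=\lambda_\tau(a)$.

At the third end, $L_3R=0$ and $L_3M_!=C_3\tau\sigma[1]$. The connecting maps become isomorphisms
\[
\alpha\colon L_3N_!\tau^{-1}\to L_3M_![1],\qquad\beta\colon L_3M_!\sigma^{-1}\to L_3N_![1].
\]
Use either of them to write $L_3N_!$ in the form~$C_3u$. When the middle term of a fibre sequence vanishes, the additivity path is the connecting isomorphism followed by the standard path $X+X[1]\rightsquigarrow0$. The standard path is natural for exact functors, so here it comes from~$K(\cT)$. Hence the loop gives
\[
[\alpha](a)-[\beta](a)=\big[\alpha\circ(\beta\tau^{-1}[-1])\big](a).
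\]
The composite on the right is an isomorphism $C_3\to C_3\tau\sigma[2]=C_3\rho^{-1}$. Up to sign, the structure map $y'$ of~$N'$ is the composite $M[-1]\to\tau N\to\tau\sigma M[1]$ of the connecting maps of~\eqref{eq:triangles}. So this isomorphism is multiplication by~$\pm y'$, and we get $\lambda_\rho(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the balanced graph of Section~\ref{subsec:final}. Let $\xi_+\in K_1(\cP_+)$ be the sum of the classes of Lemma~\ref{lem:fund} over the white vertices, and let $\xi_-\in K_1(\cP_-)$ be minus their sum over the black vertices. By Section~\ref{subsec:lambda}, the difference $L_+\xi_+-L_-\xi_-$ lies in $C_*K_1(\cT)$ at every edge.

We are free to modify $\xi_\pm$ at any vertex by classes $R_*b$ and $R'_*b$, with $b\in K_1(\cT)$. By~\eqref{eq:LR}, this moves a term $C_*b$ of the difference from one half-edge at that vertex to another. Crossing an edge from the white to the black side replaces $b$ by its image under the conjugator. As the graph is connected, we can move the whole difference to~$e_0$. By going around the double edges with conjugator~$h_j$, we can then change it by any element of $C_*(1-h_j)K_1(\cT)$. By~\eqref{eq:coinv}, we may therefore assume that
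\[
L_+\xi_+-L_-\xi_-=\omega\cdot s,\qquad s\in K_1(k),
\]
where $\omega\in K_0(\cZ)$ is the class $C_*a$ placed at~$e_0$.

The end at~$e_0$ is $\Perf(Y\times\Gm)$. Write $x_+$ and $x_-$ for the coordinates on~$\Gm$ on the two sides; they are glued by $x_+x_-=1$. At this end, $\xi_\pm$ restricts to $\pm a\cdot\{x_\pm\}$ plus a class pulled back from~$Y$. If we glue by $x_+x_-=c$ instead, with $c\in k^*$, the difference becomes $\omega\cdot(s+\{c\})$. This only rescales the isomorphism attached to~$e_0$, so Theorem~\ref{thm:glue} still applies. By our assumption on~$k$, there is a $c_0\in k^*$ with $\{c_0\}=-s$. We define $\cD_t$ to be the category obtained for $c=c_0t$, and we put $\eta_t=\delta(\omega)$. For this category,
\begin{equation}\label{eq:mismatch}
L_+\xi_+-L_-\xi_-=\omega\cdot\{t\}.
\end{equation}

\ref{main2} This follows from \eqref{eq:mismatch} and~\eqref{eq:MV}, as $\delta$ is $K_*(k)$-linear up to sign.

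\ref{main1} For $t=1$, the pair $(\xi_+,\xi_-)$ comes from a class $\xi\in K_1(\cD_1)\cong K_1(\cD_1^{\op})$. It suffices to show that $\langle\xi,\eta_1\rangle\neq0$. The functor $(X,X')\mapsto\Hom(p_+X,X')$ gives a morphism of exact sequences
\[
\begin{array}{ccccc}
\cD_1^{\op}\otimes\cS_+&\longrightarrow&\cD_1^{\op}\otimes\cP_+&\longrightarrow&\cD_1^{\op}\otimes\cZ\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
\Perf(k)&\longrightarrow&\cV&\longrightarrow&\Calk.
\end{array}
\]
The left arrow is the mapping complex of~$\cD_1$, and the right arrow is given by~$H_{\cP_+}$. Let $F'\in\cT$, and place $CF'$ at~$e_0$. It follows that $\langle\xi,\delta[CF']\rangle$ is, up to a sign independent of~$F'$, the index of the image of $L_+\xi_+$ under the functor $H_{\cP_+}(-,CF')$.

By Proposition~\ref{prop:half}, this functor kills the ends other than~$e_0$. Its composite with~$C$ is isomorphic, by projection onto the non-negative part of~\eqref{eq:Laurent}, to $F\mapsto\Hom(F,F')[x_+]$. The latter functor lifts to~$\cV$, so classes pulled back from~$Y$ contribute nothing. The class $[F]\cdot\{x_+\}$ contributes the index of multiplication by~$x_+$ on $\Hom(F,F')[x_+]$, which is $\chi(F,F')$ up to a universal sign. By bilinearity, $\langle\xi,\eta_1\rangle=\pm\chi(a,a)\neq0$.

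\ref{main3} The Chern character is multiplicative, so \ref{main1} gives $\ch(\eta_1)\neq0$. Equivalently, for $t=1$ the class $\ch(\omega)$ is not in the image of
\[
L_+-L_-\colon\HP_0(\cP_+)\oplus\HP_0(\cP_-)\longrightarrow\HP_0(\cZ).
\]
This map does not depend on~$t$, because translations of~$\Gm$ act trivially on the de Rham cohomology of $Y\times\Gm$. Hence $\ch(\eta_t)\neq0$ for all~$t$.
\end{proof}

\section{The Hodge, standard and Weil conjectures}

In this section we deduce the theorems of the introduction. The invariants $K^{\topo}$, $\HC^-$, $\HP$, $\HH$ and $\TP$ admit external products with K-theory classes, and the natural maps between them respect these products; see \cite{BGT,BGT2,Blanc}. For any of these invariants~$I$, or for $I=K$, and for any category~$\cB$, we thus have rationally defined maps
\begin{equation}\label{eq:retract}
I_{n-1}(\cB)\xrightarrow{\ \xi\boxtimes-\ }I_n(\cD_1^{\op}\otimes\cB)\xrightarrow{\ \kappa\ }I_{n-1}(\cB).
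\end{equation}
Here $\kappa$ is the contraction with~$\eta_1$ by means of $\Hom\colon\cD_1^{\op}\otimes\cD_1\to\Perf(k)$. By Theorem~\ref{thm:main}\ref{main1}, the composite is~$\pm\id$.

\begin{theorem}
Let $k=\CC$, let $E$ be an elliptic curve, and put $\cB=\cD_1^{\op}\otimes\Perf(E)$. The noncommutative Hodge conjecture and the purity conjecture fail for~$\cB$.
\end{theorem}

\begin{proof}
We have $K^{\topo}_{-1}(E)=H^1(E,\QQ)$ and
\begin{gather*}
\HC^-_{-1}(E)=\HP_{-1}(E)=H^1(E,\CC),\\
\HC^-_1(E)=H^0(E,\Omega^1_E),\qquad\HH_{-1}(E)=H^1(E,\mathscr{O}_E).
\end{gather*}
Let $\Lambda=\xi\boxtimes H^1(E,\QQ)\subset K_0^{\topo}(\cB)$. By~\eqref{eq:retract}, it has dimension~$2$, and $\ch$ is injective on $\Lambda\otimes\CC$. The image comes from $\xi\boxtimes\HC^-_{-1}(E)$, so it lies in~$F^0$.

The map $\kappa$ is injective on $\ch(\Lambda)$. It kills the Chern characters of all classes in $K_0(\cB)$, because $K_{-1}(E)=0$. So no non-zero element of $\ch(\Lambda)$ is algebraic. In Lin's formulation, the classes are compared only in $\HH_0(\cB)$. The same argument applies there, because $H^1(E,\QQ)$ injects into $H^1(E,\mathscr{O}_E)$.

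Finally, $\ch(\Lambda\otimes\CC)$ contains the line $\xi\boxtimes H^0(E,\Omega^1_E)$, which lies in~$F^1$. In a pure Hodge structure of weight~$0$, a rational subspace contained in~$F^0$ is of type $(0,0)$, and its complexification meets $F^1$ trivially. So purity fails.
\end{proof}

\begin{theorem}
Let $k=\CC$, and let $t\in\CC^*$ have infinite order. The class $\zeta=\xi\boxtimes\eta_t\in K_0(\cD_1^{\op}\otimes\cD_t)$ is numerically trivial. Its Chern character in~$\HP_0$ is non-zero, and no external power of~$\zeta$ vanishes.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}\ref{main2}, $\{t\}\cdot\zeta=0$. For any object~$X$, the functor $\Hom(X,-)$ then gives $\chi(X,\zeta)\cdot\{t\}=0$ in $\CC^*\otimes\QQ$. Hence $\chi(X,\zeta)=0$. The left and right kernels of~$\chi$ agree by Serre duality, so $\zeta$ is numerically trivial.

On the other hand, $\kappa(\ch\zeta)=\pm\ch(\eta_t)$ is non-zero by Theorem~\ref{thm:main}\ref{main3}. The last assertion follows from the K\"unneth formula for the periodic cyclic homology of smooth and proper categories.
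\end{proof}

\begin{theorem}
Let $k=\FF_q$. The noncommutative Weil conjecture fails for~$\cD_1^{\op}$.
\end{theorem}

\begin{proof}
The ring $\TP_0(k)[1/p]$ is the fraction field of the Witt vectors of~$k$. By~\eqref{eq:retract}, the image of~$\xi$ in $\TP_1(\cD_1^{\op})[1/p]$ is therefore non-zero. It is fixed by the cyclotomic Frobenius, because the trace map from K-theory factors through topological cyclic homology. So $1$ is an eigenvalue of the $q$-Frobenius in odd degree. Changing the normalisation by the periodicity of $\TP[1/p]$ multiplies all eigenvalues by an integral power of~$q$, and such a power never has absolute value~$\sqrt q$.
\end{proof}

\end{document}
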